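# Shortest Common Supersequence is hard to approximate within a polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang and Li proved in 1995 that Shortest Common Supersequence has no polynomial-time $\log^\delta k$-approximation on $k$ words unless $\mathrm{NP}\subseteq \mathrm{DTIME}(2^{\mathrm{polylog}\,n})$. Under the same assumption we rule out an $n^\delta$-approximation, where $n$ is the total input length. The reduction is deterministic and does not use the PCP theorem. We also prove NP-hardness for the factor $2^{\log^{1-\varepsilon}n}$. Polynomial inapproximability follows for flood-filling games and for Minimum Monotone Satisfying Assignment on formulas.

## 1. Introduction

In Shortest Common Supersequence (SCS) we are given $k$ words of total length $n$ over an alphabet $\Sigma$, which is part of the input. We seek a shortest word containing each of them as a subsequence. Its length is denoted by OPT. We write $S\preceq W$ if $S$ is a subsequence of $W$, and $\mathrm{QP}=\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

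### Previous results

Concatenating the words gives approximation ratio $k$, and cycling through the alphabet gives ratio $|\Sigma|$. Das and Sun [DaS] describe beating the latter asymptotically as a long-standing open problem.

Jiang and Li [JL] proved two lower bounds:

- There is no constant-factor approximation unless $\mathrm P=\mathrm{NP}$.
- For some $\delta>0$, there is no $\log^\delta k$-approximation unless $\mathrm{NP}\subseteq\mathrm{QP}$.

To my knowledge these are still the best bounds in terms of the instance size. For the closely related loading time scheduling problem with a *fixed* number $\rho$ of machines, which play the role of letters, a factor $\rho^\alpha$ is NP-hard for some $\alpha>0$ [BKN]. See also [Tov, CFS]. These results leave open whether the approximability of SCS is logarithmic, polynomial, or in between.

### New results

**Theorem 1.** There is a constant $\delta>0$ such that SCS has no polynomial-time $n^\delta$-approximation unless $\mathrm{NP}\subseteq\mathrm{QP}$. In particular, the ratios $k^\delta$ and $|\Sigma|^\delta$ are excluded.

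**Theorem 2.** For every $\varepsilon>0$, approximating SCS within $2^{\log^{1-\varepsilon}n}$ is NP-hard.

**Corollary 3.** There is $\delta>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{QP}$, none of the following has a polynomial-time $n^\delta$-approximation, where $n$ is the instance size:

1. Honey-Bee-Solitaire on trees;
2. Flood-It and Free-Flood-It on square boards;
3. Minimum Monotone Satisfying Assignment for AND/OR formulas.

For item 3, the previous hardness factors that I know under worst-case assumptions are subpolynomial [DiS, GLRZ].

Theorem 1 determines the approximability of SCS up to the value of the exponent. I do not determine the best exponent, and I do not obtain $n^\delta$ from $\mathrm P\ne\mathrm{NP}$ alone.

### Method and credit

Our construction has parallels in Fleischer and Woeginger's analysis of the Honey-Bee game [FW], whose link between flooding and supersequences we use in Corollary 3. There, one colour sequence drives many paths at once, and a quantified formula is encoded as a race along coloured paths. Their split-graph reduction also satisfies conflicting order constraints by sweeping through colours twice.

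We encode a quantified game as a race with a *single* player. Each input word runs through all answers to an existential quantifier. Two sweeps of a cycle contain every rotation of it, so each word can choose its own phase, and that phase is its answer (Section 3).

This forces every answer to be masked by an arbitrary shift. Section 4 shows how to test masked values. Sections 5 and 6 build a game with $O(\log\log N)$ stages of geometrically increasing length, where $N$ is the size of the NP instance. In some stage, a cheater must pay a factor exponential in that stage's length. Section 7 repeats the game until a fixed budget of rounds is spent, which gives a polynomial gap.

Several ingredients adapt known ideas:

- self-improvement by products [JL];
- masked proofs for covering problems [FK];
- Fourier decoding [Hås];
- consistency arguments on short lists [BK];
- square-root degree reduction for Reed–Solomon codes [BS];
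- selecting a polynomial from a list by one random evaluation [STV];
- checking products of masked values at a random point [DIO].

## 2. Two standard tools

**Lemma 4.** Suppose a measure of total mass $M$ on a finite set gives mass at least $1$ to each of $k\ge1$ subsets. Then some set of at most $M(1+\ln k)$ points meets all of them.

*Proof.* We have $M\ge1$. Sample $\lfloor M\ln k\rfloor+1$ points independently from the normalized measure. Each subset is missed with probability less than $1/k$. ∎

**Lemma 5** (hitters; cf. [Gol]). Let $U$ be a finite set and $\epsilon,\gamma\in(0,1/2]$. In time $\mathrm{poly}(|U|/\epsilon\gamma)$ one can construct a multiset of at most $|U|\gamma^{-O(1)}$ tuples in $U^F$, where $F\le\epsilon^{-O(1)}\log(1/\gamma)$, with the following property. Every $A\subseteq U$ of density at least $\epsilon$ is avoided by less than a $\gamma$ fraction of the tuples.

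*Proof.* Take an explicit constant-degree regular multigraph on $U$ whose nontrivial normalized eigenvalues have absolute value at most a constant $\lambda<1$ [AB, Ch. 21]. Choose $r=O(\log(1/\epsilon))$ with $\lambda^{2r}\le\epsilon/2$.

By the expander mixing lemma for the $r$-th power, at most half of the vertices are at distance more than $r$ from $A$. A random walk of $t$ steps stays among them with probability at most $((1+\lambda)/2)^t$. This is less than $\gamma$ for some $t=O(\log(1/\gamma))$.

For every $t$-step walk, list the vertices within distance $r$ of it. Pad these tuples to a common length by repetition. ∎

## 3. From games to supersequences

A **game** consists of:

- a finite challenge set $\Gamma$;
- an answer set $V=\mathbb F_p^a$, with $p$ prime;
- a threshold $\eta\in(0,1/2]$ and a number of rounds $d\ge1$;
- a labelling of the plays $(c_1,u_1,\dots,c_d,u_d)\in(\Gamma\times V)^d$ by letters, where each letter $\lambda$ has a weight $\omega(\lambda)>0$.

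A *position* is a sequence of complete rounds. The weight of a set of letters is the sum of their weights.

Let $B$ be a set of letters. A full play is *winning* for $B$ if its label is in $B$. A shorter position $v$ is winning if, for all challenges $c$ outside a set of density less than $\eta$, some answer $u$ makes $vcu$ winning. We call $B$ winning if the empty position is winning for it. Define

$$\mathrm{val}=\min\{\omega(B): B\text{ is winning}\}.$$

A **shift strategy** assigns an offset $\mathrm{off}(v,c)\in V$ to each position and challenge. Given *masks* $r=(r_1,\dots,r_d)\in V^d$, the prover answers $u_i=r_i+\mathrm{off}(v,c_i)$ in round $i$. The position determines the earlier masks, so offsets may depend on them. Let $B_r$ be the set of labels reached as the challenges vary. Define

$$\mathrm{hon}=\min_{\mathrm{off}}\ \max_r\ \omega(B_r).$$

**Proposition 6.** There is an absolute integer constant $c_0$ with the following property. Given a game with integer weights in $[1,\omega_{\max}]$, put

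$$H=p^a,\qquad Z=\omega_{\max}(|\Gamma|H/\eta)^d,\qquad \Theta=2^a(\eta^{-1}\log Z)^{c_0}.$$

In deterministic time $Z^{O(1)}$ one can construct an SCS instance with

$$\Theta^{-d}H^d\,\mathrm{val}\ \le\ \mathrm{OPT}\ \le\ \Theta^{d}H^d\,\mathrm{hon}.$$

The lower bound uses the following lemma.

**Lemma 7** (thinning). Let $W$ have length $L\ge1$, and put $\Lambda=\lceil\log_2L\rceil+1$. Suppose we are given $k\ge1$ tuples, each consisting of $H$ nonempty words whose concatenation is a subsequence of $W$. Then some word $W'$ of length at most $16\Lambda^2(1+\ln k)L/H$ contains at least one word of every tuple as a subsequence.

*Proof.* For each tuple, fix $H$ disjoint intervals of $W$ containing its words. An interval has *scale* $i\in\{0,\dots,\Lambda-1\}$ if its length is in $(2^{i-1},2^i]$. Assign each tuple to a scale shared by at least $H/\Lambda$ of its intervals.

The *windows* of scale $i$ are the sets $[t2^i+1,(t+2)2^i]\cap[1,L]$ for integers $0\le t<L/2^i$. There are at most $2L/2^i$ of them. Every interval of scale $i$ lies in such a window, and a window contains at most four disjoint intervals of that scale. So for each tuple assigned to scale $i$, at least $H/(4\Lambda)$ windows contain one of its intervals.

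Give each window mass $4\Lambda/H$. By Lemma 4, all tuples assigned to scale $i$ are served by a set of windows of total length at most

$$\frac{2L}{2^i}\cdot\frac{4\Lambda}{H}\cdot(1+\ln k)\cdot2^{i+1}.$$

Concatenate the chosen windows of all scales. ∎

*Proof of Proposition 6.*

**Construction.** Let $\Omega_0$ be a singleton. For $h\ge1$, let $\Omega_h$ be the multiset from Lemma 5 with $U=\Gamma\times\Omega_{h-1}$, $\epsilon=\eta/2$ and $\gamma=1/(2H)$. Use a common tuple length $F$ for all $h$.

For a position $v$ with $h$ rounds remaining and $\xi\in\Omega_h$, we define a word $S(v,\xi)$. If $h=0$ and $v$ has label $\lambda$, it consists of $\omega(\lambda)$ copies of $\lambda$. Otherwise write $\xi=((c_1,\xi_1),\dots,(c_F,\xi_F))$ and put

$$T(v,c,\xi')=\prod_{u\in V}S(vcu,\xi'),\qquad S(v,\xi)=\prod_{i=1}^F T(v,c_i,\xi_i).$$

Products denote concatenation, and $V=\{0,\dots,p-1\}^a$ is ordered lexicographically. The instance consists of the words $S(\varnothing,\xi)$ for $\xi\in\Omega_d$. Their number and their lengths are $Z^{O(1)}$.

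**Upper bound.** The *double sweep* lists $\{0,\dots,2p-1\}^a$ lexicographically and reduces each entry modulo $p$. It has length $2^aH$. For every $s\in V$ it contains $(u+s)_{u\in V}$ as a subsequence.

Fix an optimal shift strategy. Let $w(r_1,\dots,r_d)$ list each $\lambda\in B_r$ exactly $\omega(\lambda)$ times. For $i<d$, put

$$w(r_1,\dots,r_i)=\Big(\prod_{r_{i+1}\text{ in the double sweep}}w(r_1,\dots,r_{i+1})\Big)^F.$$

We claim that $S(v,\xi)\preceq w(r_1,\dots,r_i)$ whenever $v$ is an $i$-round position reachable with masks $r_1,\dots,r_i$. This is clear for $i=d$. For $i<d$, the position $vcu$ is reachable with $r_{i+1}=u-\mathrm{off}(v,c)$. By downward induction, each word $T(v,c,\xi')$ therefore fits into one double sweep, which proves the claim.

Hence $\mathrm{OPT}\le(F2^aH)^d\,\mathrm{hon}$. For large enough $c_0$ we have $F2^a\le\Theta$.

**Lower bound.** Let $W_d$ be an optimal supersequence. Given $W_h$, apply Lemma 7 to all words $T(v,c,\xi')\preceq W_h$ where $v$ has $h$ rounds remaining. This gives $W_{h-1}$ such that

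$$T(v,c,\xi')\preceq W_h\quad\Longrightarrow\quad S(vcu,\xi')\preceq W_{h-1}\ \text{ for some }u.\tag{1}$$

We may assume $|W_{h-1}|\le|W_h|$, since $W_h$ itself satisfies (1). All lengths and numbers of tuples are then $Z^{O(1)}$. So $|W_{h-1}|\le\Theta|W_h|/H$ for large enough $c_0$.

Let $B$ consist of the letters $\lambda$ that occur at least $\omega(\lambda)$ times in $W_0$. Then $\omega(B)\le(\Theta/H)^d\,\mathrm{OPT}$. It remains to show that $B$ is winning.

Call a position $v$ with $h$ rounds remaining *rich* if $S(v,\xi)\preceq W_h$ for at least a $1/(2H)$ fraction of $\xi\in\Omega_h$. The empty position is rich. We show by induction on $h$ that rich positions are winning. The case $h=0$ is the definition of $B$.

Let $v$ be rich, with $h\ge1$. By Lemma 5, the pairs $(c,\xi')$ with $T(v,c,\xi')\not\preceq W_h$ have density less than $\eta/2$. So for all $c$ outside a set of density less than $\eta$, at least half of the $\xi'$ satisfy $T(v,c,\xi')\preceq W_h$. For each such $c$, (1) and averaging over the $H$ answers give a rich position $vcu$. Thus $v$ is winning. ∎

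## 4. Testing a hidden vector

We describe games as sequences of **moves**. A move occupies a block of rounds and has an outcome. The rest of the game depends on that block only through the outcome. There are three kinds of move, implemented in Sections 6 and 8.

- **Selection.** The outcome is determined by the challenges. From a winning position, *every* outcome is winning.
- **Toss.** The outcome is determined by the challenges. From a winning position, *at least $9/10$* of the outcomes are winning.
- **Reply.** The outcome lies in a finite field $E$ of characteristic $p$. It is a fixed surjective $\mathbb F_p$-linear function of the answers in the block. From a winning position, *some* outcome is winning.

The *mask of a reply* is the same linear function applied to the masks of its block. A shift strategy can make a reply equal to its mask plus any element of $E$ determined before the move.

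A **site** $s$ has a field $E$, a dimension $m$ and a weight $\omega(s)$. It owns the letters $(s,\zeta,t)$ with $\zeta\in E^m$ and $t\in E$. Each has weight $\omega(s)/|E|^m$.

A **claim** is a system of equations $\langle v,X\rangle=b$ in an unknown $X\in E^m$. We identify it with the $E$-subspace $A\subseteq E^{m+1}$ spanned by its pairs $(v,b)$. To **test $A$ at $s$**, play three moves:

1. toss $\zeta\in E^m$;
2. reply $t\in E$;
3. toss $(v,b)\in A$, and end with the letter $(s,\zeta+v,t+b)$.

Suppose $X$ satisfies $A$ and the prover replies $t=\langle\zeta,X\rangle+\rho$, where $\rho$ is the mask. Then the final letter lies in

$$\{(s,\zeta',\langle\zeta',X\rangle+\rho):\zeta'\in E^m\}.\tag{2}$$

This set has weight $\omega(s)$ and does not depend on $A$.

For a set $B$ of letters, put $B_s=\{(\zeta,t):(s,\zeta,t)\in B\}$ and $\sigma_s=|B_s|/|E|^m$. The letters of $B$ at $s$ then have weight $\omega(s)\sigma_s$.

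Call $A$ *accepted at $s$* if, for at least $9/10$ of all $\zeta$, there is $t$ such that at least $9/10$ of the coset $(\zeta,t)+A$ lies in $B_s$. If a test starts from a winning position, its claim is accepted.

**Lemma 8.** If $\sigma_s\le|E|/100$, there is a set $\mathrm{List}(s)\subseteq E^m$ with

$$|\mathrm{List}(s)|\le2\sigma_s\big(1+(m+1)^2\ln|E|\big)$$

that contains a solution of every claim accepted at $s$.

*Proof.* Let $\phi$ be the indicator function of $B_s$, and let $\psi$ be a nontrivial additive character of $E$. Expand $\phi$ in the characters

$$\chi_{\xi,c}(\zeta,t)=\psi(\langle\xi,\zeta\rangle-ct),$$

with coefficients normalized so that $\sum|\hat\phi(\xi,c)|^2=\sum\phi^2=|B_s|$. Define a measure on $E^m$ by

$$\mu(X)=\frac{2}{|E|^m}\sum_{c\ne0}|\hat\phi(cX,c)|^2 .$$

Its total mass is at most $2\sigma_s$.

Let $A$ be accepted, and put $A^+=A+(\{0\}\times E)$. Let $\phi_A$ and $\phi_{A^+}$ be the averages of $\phi$ over cosets of these subspaces.

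The function $\phi_{A^+}$ depends only on $\zeta$ and has mean at most $1/100$. So it is at most $1/10$ for at least $9/10$ of all $\zeta$. Hence, for at least $8/10$ of all $\zeta$, some $t$ has $(\phi_A-\phi_{A^+})(\zeta,t)\ge8/10$. Therefore

$$\sum_{\zeta,t}(\phi_A-\phi_{A^+})^2\ge0.8^3|E|^m\ge|E|^m/2.$$

Averaging over a subspace keeps exactly the characters that are trivial on it. The character $\chi_{\xi,c}$ is trivial on $A$ exactly when $\langle\xi,v\rangle=cb$ for all $(v,b)\in A$. It is trivial on $A^+$ exactly when, in addition, $c=0$.

By Parseval, the last displayed sum is the total of $|\hat\phi(\xi,c)|^2$ over the pairs with $c\neq 0$ for which $\xi/c$ solves $A$. So the solutions of $A$ have $\mu$-mass at least $1$. There are at most $|E|^{(m+1)^2}$ subspaces, and Lemma 4 finishes the proof. If no claim is accepted, take the empty list. ∎

## 5. Short lists force a solution

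We reduce from positive 1-in-3-SAT, which is NP-complete [Sch]. A clause is a triple of variable indices, and exactly one of its three variables must be $1$. Let $N=2^{2^{J-1}}$ bound the numbers of variables and clauses. Rounding up to this form at most squares the size.

Fix the constants

$$C=1000(2c_0+4),\qquad a=31C^4 .$$

Throughout Sections 5–7, $N$ is sufficiently large in terms of these constants. Choose a prime $p\in(N,2N)$. Any fixed polynomial in $\log N$ is then smaller than $p$, and $C^J$ is bounded by such a polynomial.

Let $K_0\subset K_1\subset\dots\subset K_{J+3}=K$ be fields of sizes $q_j=|K_j|=p^{C^j}$. For $1\le j\le J$, put $D_j=2^{2^{J-j}}$. Thus $D_1=N$, $D_J=2$ and $D_j=D_{j+1}^2$.

### Objects

There is one object $o_1$ of level 1. An object $o$ of level $j<J$ has children $(o,\mathrm{row},t)$ and $(o,\mathrm{col},t)$ of level $j+1$, for every $t\in K_{j+1}$. By induction, there are at most $q_j^2$ objects of level $j$.

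Put $\pi(o_1)=1$. For a child $o'$ as above, put $\pi(o')=1$ if $t\in K_j$, and $\pi(o')=1/q_{j+1}$ otherwise. Then

$$\sum_{o\text{ of level }j}\pi(o)\le4q_{j-1}^3 .\tag{3}$$

A satisfying assignment gives each level-$j$ object an *honest polynomial* $g_o\in K_j[X]$ of degree less than $D_j$, as follows. The polynomial $g_{o_1}$ interpolates the assignment at the points $1,\dots,N$. For $j<J$, write uniquely

$$g_o(X)=f_o(X,X^{D_{j+1}}),$$

where $f_o$ has degree less than $D_{j+1}$ in each variable. The children receive $g_{(o,\mathrm{row},t)}=f_o(\cdot,t)$ and $g_{(o,\mathrm{col},t)}=f_o(t,\cdot)$.

### A constraint graph

We define a directed acyclic multigraph that does not depend on the assignment. Each vertex $v$ has a stage and four *entries*. We name the entries after their honest values. These values form a vector $x_v$, padded with zeros to length four.

In the table, $o$ has level $j$, and $\alpha\in K_j^3$, $b\in K_j^2$, $z\in K_{j+1}^2$.

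| Vertex | Exists for | Stage | Honest entries |
|---|---|---|---|
| Root | | 1 | none |
| Start$(z)$ | $j=1$ | 1 | $f_{o_1}(z)$ |
| Eval$(o,\alpha)$ | $j\ge2$ | $j$ | $g_o(\alpha_1),g_o(\alpha_2),g_o(\alpha_3)$ |
| Anchor$(o,\alpha,z)$ | $j<J$; if $j=1$, only clauses $\alpha$ | $j$ | $g_o(\alpha_1),g_o(\alpha_2),g_o(\alpha_3),f_o(z)$ |
| Key$(o,z)$ | $j<J$ | $j$ | $f_o(z)$ |
| Rect$(o,z,b)$ | $j<J$ | $j+1$ | $f_o(b),f_o(b_1,z_2),f_o(z_1,b_2),f_o(z)$ |
| Coef$(o)$ | $j=J$ | $J$ | the two coefficients of $g_o$ |

The entry $f_o(z)$ is called the *key*. The only *vertex equations* are at the vertices Anchor$(o_1,\alpha,z)$. They are $x_i^2=x_i$ for $i=1,2,3$, and $x_1+x_2+x_3=1$.

Outgoing edges are grouped into *random* and *universal* bundles. Each edge carries linear equations between the entries of its two ends.

- Root has a random bundle to all Start$(z)$, with no equations.
- Start$(z)$ has a universal bundle to all Anchor$(o_1,\alpha,z)$. The keys must agree.
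- For $j<J$, Eval$(o,\alpha)$ has a random bundle to all Anchor$(o,\alpha,z)$. The first three entries must agree.
- For $j=J$, Eval$(o,\alpha)$ has a one-edge universal bundle to Coef$(o)$. Its first three entries must be the values at $\alpha_1,\alpha_2,\alpha_3$ of the polynomial with those coefficients.
- Anchor$(o,\alpha,z)$ has a one-edge universal bundle to Key$(o,z)$. The keys must agree.
- Anchor$(o,\alpha,z)$ also has a universal bundle to all Rect$(o,z,b)$. The keys must agree. Whenever $b=(\alpha_i,\alpha_i^{D_{j+1}})$, the entries $g_o(\alpha_i)$ and $f_o(b)$ must also agree.
- Rect$(o,z,b)$ has a universal bundle of four edges, one for each side of the rectangle. They go to Eval$((o,\mathrm{row},t),(b_1,z_1,z_1))$ for $t=b_2,z_2$, and to Eval$((o,\mathrm{col},t),(b_2,z_2,z_2))$ for $t=b_1,z_1$. The first two entries of the head must equal the corresponding two corner entries.

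The honest vectors satisfy all these equations.

The stage of an edge is the stage of its head. All vertices and edges will be sites. Stage $j$ has $O(q_j^5q_{j+1}^2)$ sites, and hence at most $q_{j+1}^3$. Their weights are

$$\omega(\mathrm{Key}(o,z))=\pi(o)/q_{j+1}^2,\qquad\omega(\mathrm{Coef}(o))=\pi(o),\qquad\omega(s)=q_{j+1}^{-3}\ \text{ otherwise}.$$

Using (3), the sites of stage $j$ satisfy

$$q_{j+1}^{-3}\le\omega(s)\le1,\qquad\sum_{s\text{ of stage }j}\omega(s)\le q_{j-1}^4 .\tag{4}$$

### Soundness for lists

Suppose each vertex $v$ has a list $L(v)\subseteq K^4$ of vectors satisfying its vertex equations. We define *live* vectors recursively from the sinks.

A vector $x\in L(v)$ *extends along* an edge $v\to v'$ if some live $x'\in L(v')$ satisfies the edge equations together with $x$. It is **live** if it extends along every edge of each universal bundle of $v$, and along at least $9/10$ of the edges of each random bundle of $v$.

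**Lemma 9.** Suppose $L(\mathrm{Root})$ contains a live vector and, for every $j$,

$$\sum_{v\text{ of stage }j}\omega(v)|L(v)|\le q_j^{1/8}.$$

Then the 1-in-3-SAT instance is satisfiable.

*Proof.* We prove the following statement for $j=J,J-1,\dots,2$.

> $(\mathrm H_j)$ The objects $o$ of level $j$ have sets $\mathcal P(o)\subseteq K[X]$ of polynomials of degree less than $D_j$, with $\sum_o\pi(o)|\mathcal P(o)|\le q_j^{1/6}$. For every live $x$ at Eval$(o,\alpha)$, some $G\in\mathcal P(o)$ satisfies $G(\alpha_i)=x_i$ for $i=1,2,3$.

For $(\mathrm H_J)$, take the polynomials whose coefficients are listed at Coef$(o)$.

Now let $1\le j<J$ and assume $(\mathrm H_{j+1})$. Fix an object $o$ of level $j$, and write $Q=q_{j+1}$ and $\Delta=D_{j+1}$.

**Step 1: most points separate the lists.** Call $z\in K_{j+1}^2$ *separating* if both of the following hold:

- evaluation at $z_1$ is injective on $\mathcal P(o,\mathrm{row},t)$ for every $t\in K_j\cup\{z_2\}$;
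- evaluation at $z_2$ is injective on $\mathcal P(o,\mathrm{col},t)$ for every $t\in K_j\cup\{z_1\}$.

For $t\in K_j$ these sets have size at most $Q^{1/6}$, because $\pi=1$. For uniform $t\in K_{j+1}$ their expected size is at most $Q^{1/6}$, because $\pi\ge1/Q$. That size therefore exceeds $Q^{1/4}$ with probability at most $Q^{-1/12}$.

Two distinct polynomials from these sets agree at fewer than $N$ points. Since $z_1$ and $z_2$ are independent, a uniform $z$ fails to be separating with probability at most

$$2Q^{-1/12}+2(q_j+1)NQ^{-1/2}\le1/10 .$$

**Step 2: a key determines a polynomial.** Fix a separating $z$ and a value $\kappa\in K$. We show:

> $(*)$ There is a polynomial $G_{z,\kappa}$ of degree less than $D_j$ such that, for all $\alpha$, every live $x$ at Anchor$(o,\alpha,z)$ with key $\kappa$ satisfies $x_i=G_{z,\kappa}(\alpha_i)$ for $i=1,2,3$.

If there is no such $x$, take the zero polynomial. Otherwise, every Rect$(o,z,b)$ has a live vector with key $\kappa$. Let $(w,w',w'',\kappa)$ be any such vector. Its four edges and $(\mathrm H_{j+1})$ give polynomials with

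$$\begin{aligned}
G_1&\in\mathcal P(o,\mathrm{row},z_2),&G_1(z_1)&=\kappa,&G_1(b_1)&=w',\\
G_2&\in\mathcal P(o,\mathrm{col},z_1),&G_2(z_2)&=\kappa,&G_2(b_2)&=w'',\\
G_3&\in\mathcal P(o,\mathrm{row},b_2),&G_3(z_1)&=w'',&G_3(b_1)&=w,\\
G_4&\in\mathcal P(o,\mathrm{col},b_1),&G_4(z_2)&=w',&G_4(b_2)&=w.
\end{aligned}$$

Since $z$ is separating, $\kappa$ determines $G_1$ and $G_2$. Then $(\kappa,b_2)$ determines $G_3$, and $(\kappa,b_1)$ determines $G_4$. So $w$ is a well-defined function $\Phi(b)$ on $K_j^2$. Every row and every column of $\Phi$ is a polynomial of degree less than $\Delta$.

Interpolate $\Delta$ of the rows by a bivariate polynomial of degree less than $\Delta$ in each variable. It agrees with $\Phi$ at $\Delta$ points of every column, and hence everywhere. Call this polynomial $\Phi$ as well, and put $G_{z,\kappa}(X)=\Phi(X,X^\Delta)$. Its degree is less than $\Delta^2=D_j$. The edges from Anchor$(o,\alpha,z)$ to Rect$(o,z,(\alpha_i,\alpha_i^\Delta))$ now give $(*)$.

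**Step 3: $(\mathrm H_j)$ for $j\ge2$.** For each separating $z$ and each vector in $L(\mathrm{Key}(o,z))$, with key $\kappa$ say, put mass $2/Q^2$ on $G_{z,\kappa}$.

Let $x$ be live at Eval$(o,\alpha)$. For at least $8/10$ of all $z$, the point $z$ is separating and $x$ extends to a live vector at Anchor$(o,\alpha,z)$. The key of that vector occurs in $L(\mathrm{Key}(o,z))$. By $(*)$, the polynomials matching $x$ have mass at least $1$.

There are at most $|K|^7$ pairs $(\alpha,x)$, and $2(1+7\ln|K|)\le p$. Lemma 4 gives a set $\mathcal P(o)$ matching all of them, with

$$|\mathcal P(o)|\le pQ^{-2}\sum_z|L(\mathrm{Key}(o,z))| .$$

Multiply by $\pi(o)$ and sum over $o$. The result is at most $p\,q_j^{1/8}\le q_j^{1/6}$, which proves $(\mathrm H_j)$.

**Step 4: the top level.** Apply Steps 1 and 2 to $o_1$. The live vector at Root extends to a live vector at Start$(z)$ for some separating $z$. Let $\kappa$ be its key. For every clause $\alpha$, it extends further to a live vector at Anchor$(o_1,\alpha,z)$ with key $\kappa$.

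By $(*)$ and the vertex equations, the values of $G_{z,\kappa}$ on each clause lie in $\{0,1\}$ and sum to $1$. Since $p>3$, they form a satisfying assignment. ∎

## 6. The base game

Take $\Gamma=V=\mathbb F_p^a$ and $\eta=1/p$. Put

$$\ell_j=C^{j-1},\qquad d_j=50\ell_j,\qquad E_j=K_{j+3}.$$

A site of stage $j$ uses the field $E_j$. The unknown at a vertex is a pair $(y,Y)\in E_j^5\times E_j^{5\times5}$, so $m=30$. The unknown at an edge is a pair $(y,y')\in E_j^5\times E_j^5$, so $m=10$. A letter has the stage of its site.

The base game has variable length. A play that ends in a letter of stage $j$ will last exactly $d_j$ rounds. Winning positions and shift strategies are defined as before.

### Implementing the moves

A *move of stage $j$* lasts $2\ell_j$ rounds.

**Selections.** A selection from at most $q_{j-1}^2=p^{2\ell_j}$ options applies a fixed surjection to the first coordinates of the challenges. In each round, one losing value of the first coordinate would make a $1/p$ fraction of the challenges losing. So all outcomes from a winning position are winning.

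**Tosses.** A toss in an $\mathbb F_p$-space of size at most $|E_j|^{31}=p^{a\ell_j}$ applies a fixed linear surjection to the challenges. From a winning position, the fraction of losing outcomes is at most $2\ell_j/p\le1/10$, by a union bound over the rounds.

**Replies.** A reply in $E_j$ applies a fixed linear surjection to the answers.

### The rules

Write $h_\theta=(1,\theta,\theta^2,\theta^3,\theta^4)^{\mathsf T}$. The game starts with a toss $\theta\in E_1$ and a reply $u\in E_1$, both of stage 1. It then enters the state $(\mathrm{Root},\theta,u)$.

In a state $(v,\theta,u)$ with $v$ of stage $j$, a selection of stage $j$ chooses either the vertex test or one of the bundles of $v$.

**Vertex test.** Test at $v$ the claim

$$\langle h_\theta,y\rangle=u,\qquad Yh_\theta=uy,$$

together with the vertex equations. Here $y=(y_0,\dots,y_4)$, and the vertex equations are linearized by reading $x_i$ as $y_i$ and $x_i^2$ as $Y_{ii}$.

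**Bundle.** Let $j'\in\{j,j+1\}$ be the stage of its edges. Play the following moves of stage $j'$.

1. Choose an edge $e:v\to v'$ of the bundle. Use a selection if the bundle is universal, and a toss of $z$ if it is random.
2. Toss $\theta'\in E_{j'}$.
3. Reply $u'\in E_{j'}$.
4. Select whether to enter the state $(v',\theta',u')$ or to run the edge test.

**Edge test.** Test at $e$ the claim $\langle h_\theta,y\rangle=u$ and $\langle h_{\theta'},y'\rangle=u'$, together with the edge equations on $(y_1,\dots,y_4)$ and $(y'_1,\dots,y'_4)$.

The moves of a test have the stage of its site. A universal bundle of stage $j'$ has at most $q_{j'-1}^2$ edges, so every selection fits into one move.

A path contains at most four vertices of each stage. Each vertex accounts for at most five moves, and the final test for three. So a play ending in stage $j$ uses at most $\sum_{i\le j}46\ell_i\le d_j$ rounds. Pad it with ignored rounds to length $d_j$.

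**Proposition 10.**

(a) If the instance is satisfiable, there is a shift strategy such that, for all masks and all $j$, the reachable letters of stage $j$ have weight at most $q_{j-1}^4=p^{0.08d_j}$.

(b) If it is unsatisfiable, then for every winning $B$ there is a $j$ such that the letters of $B$ in stage $j$ have weight more than $q_j^{1/10}=p^{Cd_j/500}$.

*Proof of (a).* All paths from Root to a given vertex $v$ pass through the same sequence of vertex types and stages. Hence the reply that introduces $v$ always occupies the same rounds. The same holds for the reply inside the test at a given site $s$. Once $r$ is fixed, the masks $\rho_v$ and $\rho'_s$ of these replies therefore depend only on $v$ and $s$ respectively.

Put $y_v=(\rho_v,x_v)$. When $v$ is introduced with the toss $\theta$, reply

$$\langle h_\theta,y_v\rangle=\rho_v+\sum_{i=1}^4\theta^i(x_v)_i .$$

In a test, use the vector $(y_v,y_vy_v^{\mathsf T})$ at a vertex $v$, and $(y_v,y_{v'})$ at an edge $v\to v'$. Use offset zero in all other rounds.

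This is a shift strategy. The vector used at a site depends only on the site and $r$, and it satisfies every claim that arises there. By (2), the reachable letters at $s$ have weight at most $\omega(s)$. Now apply (4).

*Proof of (b).* Suppose $B$ is winning and has weight at most $q_j^{1/10}$ in each stage $j$. We show that the instance is satisfiable.

By (4), every site of stage $j$ has $\sigma_s\le q_{j+1}^4\le|E_j|/100$. Lemma 8 gives lists with $|\mathrm{List}(s)|\le p\sigma_s$. Hence

$$\sum_{s\text{ of stage }j}\omega(s)|\mathrm{List}(s)|\le p\,q_j^{1/10}\le q_j^{1/8}.\tag{5}$$

In particular, the lists of stage $j$ have total size at most $q_{j+1}^4$.

Let $L(v)$ consist of the vectors $(y_1,\dots,y_4)$ that satisfy the vertex equations and come from some $(y,yy^{\mathsf T})\in\mathrm{List}(v)$. By (5) and Lemma 9, it suffices to find a live vector at Root.

Let $U_j\subseteq K^5$ consist of all vectors $y$ and $y'$ that occur in lists of sites of stage $j$ or $j+1$. Then $|U_j|\le4q_{j+2}^4$. Call $\theta\in E_j$ *good for stage $j$* if:

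1. the map $y\mapsto\langle h_\theta,y\rangle$ is injective on $U_j$;
2. $(Y-yy^{\mathsf T})h_\theta\ne0$ whenever $(y,Y)$ is listed at a vertex of stage $j$ and $Y\ne yy^{\mathsf T}$.

Each pair of vectors in condition 1 and each list element in condition 2 excludes at most four values of $\theta$. So only $O(q_{j+2}^8)$ of the $q_{j+2}^C$ values are excluded. More than half are good.

**Claim.** If the state $(v,\theta,u)$ is winning and $\theta$ is good for the stage $j$ of $v$, then some $y\in U_j$ has $\langle h_\theta,y\rangle=u$ and $(y_1,\dots,y_4)$ live in $L(v)$.

We argue by induction from the sinks. The vertex test is winning, so some $(y,Y)\in\mathrm{List}(v)$ satisfies its claim. Then $(Y-yy^{\mathsf T})h_\theta=uy-uy=0$, so $Y=yy^{\mathsf T}$ by condition 2. Thus $x=(y_1,\dots,y_4)$ lies in $L(v)$.

Every edge of a universal bundle of $v$ leads to a winning position, and so do at least $9/10$ of the edges of a random bundle. Let $e:v\to v'$ be such an edge, of stage $j'$. Choose a $\theta'$ that is both winning and good for stage $j'$, and then a winning $u'$. Both options of the last selection are winning, which gives two things:

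- By induction, some $y'\in U_{j'}$ has $\langle h_{\theta'},y'\rangle=u'$ and $(y'_1,\dots,y'_4)$ live in $L(v')$.
- Some $(\tilde y,\tilde y')\in\mathrm{List}(e)$ satisfies the edge equations, with $\langle h_\theta,\tilde y\rangle=u$ and $\langle h_{\theta'},\tilde y'\rangle=u'$.

We have $\tilde y\in U_j$ and $\tilde y'\in U_{j'}$. Condition 1 gives $\tilde y=y$ and $\tilde y'=y'$. So $x$ extends along $e$. Hence $x$ is live, which proves the Claim.

The opening toss has an outcome that is both winning and good. The Claim then gives a live vector at Root. ∎

## 7. Proofs of Theorem 1 and Corollary 3

Play the base game repeatedly. Start a new copy whenever the previous one has ended and fewer than $d_J$ rounds have been used. Then pad with ignored rounds to exactly $d=2d_J$ rounds.

The label of a play is the sequence $(\lambda_1,\dots,\lambda_i)$ of letters produced by the copies. Its weight is the product of their weights. A letter determines the length of its copy, so between copies the remaining game depends only on the letters produced so far.

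**Satisfiable instances.** Use the strategy of Proposition 10(a) in every copy, and fix the masks. There are at most $J^{d_J}\le p^{d/2}$ possible sequences of stages $(j_1,\dots,j_i)$.

For a fixed sequence of stages, each copy starts at a fixed round and so sees fixed masks. The reachable labels with this sequence therefore lie in a product set of weight at most $\prod_t p^{0.08d_{j_t}}\le p^{0.08d}$. Hence

$$\mathrm{hon}\le p^d .$$

**Unsatisfiable instances.** Let $B$ be winning. Consider a winning position between copies, after $t$ rounds and with letters $\lambda_1,\dots,\lambda_i$. We claim that the suffixes completing these letters to a member of $B$ have total product weight at least $p^{C(d_J-t)/500}$.

We use downward induction on $t$. If $t\ge d_J$, the empty suffix has weight $1$, which suffices.

Otherwise, the letters $\lambda_{i+1}$ that lead to winning positions form a winning set of the base game. By Proposition 10(b), those of some stage $j$ have weight at least $p^{Cd_j/500}$. By induction, each has completions of weight at least $p^{C(d_J-t-d_j)/500}$. Suffixes with different first letters are distinct, so the claim follows.

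Taking $t=0$ gives

$$\mathrm{val}\ge p^{Cd/1000}=p^{(2c_0+4)d}.$$

**The SCS instance.** All weights are integer powers of $p$. A base letter of stage $j$ has weight at most $1$ and at least $q_{j+1}^{-3}|E_j|^{-30}\ge p^{-ad_j}$. After multiplication by $p^{ad}$, the weights of the repeated game are therefore integers in $[1,p^{ad}]$.

Apply Proposition 6. Here $Z=p^{O(d)}$ and $d=100C^{J-1}=\mathrm{polylog}\,N$, so $\Theta\le p^{c_0+1}$. Put $\tau=H^dp^{ad}p^{(c_0+2)d}$. Then

$$\text{satisfiable}\ \Rightarrow\ \mathrm{OPT}\le\tau,\qquad\quad\text{unsatisfiable}\ \Rightarrow\ \mathrm{OPT}\ge p^d\tau .$$

The fields have size $p^{O(d)}$ and can be constructed by exhaustive search. The whole reduction takes deterministic time $p^{O(d)}=2^{\mathrm{polylog}\,N}$.

In particular, $n\le p^{c_1d}$ for an absolute constant $c_1$. With $\delta=1/(2c_1)$ we have $n^\delta<p^d$. A polynomial-time $n^\delta$-approximation would therefore decide 1-in-3-SAT in quasi-polynomial time. This proves Theorem 1. ∎

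*Proof of Corollary 3.*

1. As in [CJMS], replace every letter $\lambda$ by $\lambda\lambda'$, where $\lambda'$ is a new letter. This exactly doubles OPT, because the primed and the unprimed letters of a solution each form a supersequence. Consecutive letters are now distinct. As in [FW], attach one coloured path per word to a start node of a new colour. A colour sequence conquers this tree exactly when it is a common supersequence.

2. Clifford et al. [CJMS, Lemma 1] turn an SCS instance, in polynomial time, into a square board whose optimum is exactly $2\,\mathrm{OPT}$. They do so for both versions of the game.

3. Write the repeated game, with its integer weights, as the formula $\bigwedge_{c_1}\bigvee_{u_1}\cdots\bigwedge_{c_d}\bigvee_{u_d}$. Give each letter $\lambda$ its own $\omega(\lambda)$ variables, and replace each leaf labelled $\lambda$ by their conjunction. The formula has size $p^{O(d)}$. Every set $B_r$ gives a satisfying assignment. Conversely, in a satisfying assignment, the letters whose variables are all true form a winning set. So the minimum number of true variables lies between val and hon, and the gap is at least $p^d$. ∎

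## 8. Proof of Theorem 2

We use the following theorem, with the field taken to be a prime field $\mathbb F_p$. Nothing in the preceding sections depends on it.

**Theorem** (Dinur, Fischer, Kindler, Raz and Safra [DFKRS]). For every $0<\beta<1$ there is a constant $D$ for which the following is NP-hard. Given $M$ quadratic equations over a field $\mathbb F$ with $\log|\mathbb F|$ of order $\log^\beta M$, each involving at most $D$ variables, distinguish satisfiable systems from systems in which every assignment satisfies at most a $2/|\mathbb F|$ fraction of the equations.

Take $\beta>1-\varepsilon$. Add dummy variables so that each equation has exactly $D$ distinct variables, in numbered slots.

**Sites.** All sites use the field $\mathbb F_p$.

- Each equation is a site of weight $1$. Its unknowns are $x_k,\rho_k,P_{kl},R_{kl}$ for $k,l\in[D]$, so its dimension is $m=2D+2D^2$.
- For each variable $\nu$ and slot $k$ in which it occurs, $(\nu,k)$ is a site with unknowns $x,\rho$. Its weight is the number of equations having $\nu$ in slot $k$.

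**The game.** Toss an equation $i$, toss $\theta\in\mathbb F_p$, and take $D$ replies $u_1,\dots,u_D$. Then select $k\in\{0,\dots,D\}$.

If $k\ge1$, test $u_k=\rho+\theta x$ at $(\nu,k)$, where $\nu$ is the variable in slot $k$ of equation $i$.

If $k=0$, test at site $i$ the equations

$$u_{k'}=\rho_{k'}+\theta x_{k'},\qquad u_{k'}x_l=R_{k'l}+\theta P_{k'l}\qquad(k',l\in[D]),$$

together with equation $i$, linearized by reading $x_{k'}x_l$ as $P_{k'l}$.

Take $a=1$, $\eta=1/(10(D+1))$ and $\Gamma=[M]\times\{0,\dots,D\}\times\mathbb F_p^{m+1}$. Each move then takes one round, with selections and tosses reading the appropriate component of the challenge. So $d=D+6$.

**Completeness.** Given a solution, use its values for the $x_k$ and the masks of the $D$ replies for the $\rho_k$. Put $P_{kl}=x_kx_l$ and $R_{kl}=\rho_kx_l$. By (2), $\mathrm{hon}\le(D+1)M$.

**Soundness.** Put $t=p^{1/(3D)}$, and suppose a winning set $B$ has weight at most $tM$. Let $\tau_i$ be the sum of $\sigma_s$ over the $D+1$ sites used by equation $i$. Then $\sum_i\tau_i=\omega(B)$. So at least $0.4M$ equations are winning outcomes of the first toss and have $\tau_i\le2t$.

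For large $M$, Lemma 8 gives every site with $\sigma_s\le2t$ a list of size at most $L=O(t\log p)$. Give the other sites empty lists.

Fix one of these $0.4M$ equations. All but $O(L^2)=o(p)$ values of $\theta$ have both of the following properties:

- The map $(x,\rho)\mapsto\rho+\theta x$ is injective on all pairs $(x,\rho)$ and $(x_k,\rho_k)$ in the lists of its $D+1$ sites.
- For every element of the equation's list and all $k,l$ with $P_{kl}\ne x_kx_l$, we have $R_{kl}-\rho_kx_l+\theta(P_{kl}-x_kx_l)\ne0$.

Choose a winning $\theta$ with these properties, and winning replies. All $D+1$ claims are then accepted.

By the second property, the listed solution of the equation's claim has $P_{kl}=x_kx_l$. So $(x_1,\dots,x_D)$ solves the equation. By the first property, each $x_k$ occurs in the list of the corresponding site $(\nu,k)$.

Now assign each variable, independently, a uniformly random value among the at most $DL$ values in its lists, or an arbitrary value if there are none. The expected fraction of satisfied equations is at least $0.4(DL)^{-D}$, which exceeds $2/p$ for large $M$. Thus no-instances have $\mathrm{val}>tM$.

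**The SCS instance.** Multiply the weights by $p^m$ to make them integers, and apply Proposition 6. Now $Z=M^{O(1)}$ and $\Theta^{2d}=\mathrm{polylog}\,M$. The reduction takes polynomial time, and its gap is

$$\frac{p^{1/(3D)}}{\mathrm{polylog}\,M}=2^{\Omega(\log^\beta M)} .$$

Since $n\le M^{O(1)}$ and $\beta>1-\varepsilon$, this exceeds $2^{\log^{1-\varepsilon}n}$ for large $M$. ∎
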